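\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\title{Testing on ellipsoids for smooth and singular averages over 2D surfaces of any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find, up to its boundary, the set of $(p,q)$ for which convolution with a smooth or singular density on a two-dimensional surface of finite type in $\R^d$ maps $L^p$ to $L^q$. The codimension is arbitrary, and no nondegeneracy, homogeneity or analyticity is assumed. When $1/p+1/q\geq 1$ it is enough to test the operator on characteristic functions of ellipsoids, and duality gives the other exponents. On the line $q=p'$ the test reduces to Oberlin's affine curvature condition $\mu(K)\leq C|K|^\sigma$. Apart from the endpoint, this condition is therefore sufficient as well as necessary for every such surface. For smooth densities on finite type manifolds of arbitrary dimension and codimension, we show that Oberlin's condition always yields at least half of the gain in integrability that it allows.
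\end{abstract}

\section{Background and Theorem Statements}

\subsection{Averages over surfaces}

Let $\gamma$ be a smooth map from an open set $U\subset\R^k$ into $\R^d$, $d\geq 3$. We study the Radon transform
$$Rf(x)=\int_U f(x-\gamma(u))\,\phi(u)\,du \eqno (1.1)$$
Thus $Rf=f*\mu$, where $\mu$ is the image of $\phi(u)\,du$ under $\gamma$. The density will have the form
$$\phi(u)=\psi(u)\prod_{i=1}^m|g_i(u)|^{a_i} \eqno (1.2)$$
Here $\psi\in C_c^\infty(U)$ is nonnegative, the $a_i$ are real, and the $g_i$ are smooth with no zero of infinite order on ${\rm supp}\,\psi$. We assume that $\prod_i|g_i|^{a_i}\in L^r({\rm supp}\,\psi)$ for some $r>1$. We also assume that $\gamma$ has finite type, meaning that
$${\rm span}\{\partial^I\gamma(u):|I|\geq 1\}=\R^d \quad\hbox{ for all } u\in{\rm supp}\,\psi \eqno (1.3)$$
If $(1.3)$ fails at a point near which $\phi$ is bounded below, then $R$ has no $L^p$ to $L^q$ bound with $p<q$. We do not require $\gamma$ to be an immersion.

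For surfaces in $\R^3$ with densities behaving like $|u|^{-\beta}$, Greenblatt [G1] proved sharp bounds for the maximal averages and for the number of $L^p$ derivatives gained by $R$, in terms of a single index $g$ describing sublevel set growth. Our subject is the gain in integrability. In general this is not governed by one index. Our main theorem says that for $k=2$ it is governed by one family of test functions, whatever the surface and the codimension.

\begin{theorem}
Let $k=2$, and suppose that $1\leq p<q\leq\infty$ and ${1\over p}+{1\over q}\geq 1$. If there is a constant $C$ such that
$$\|R1_K\|_{L^q}\leq C|K|^{1\over p}\quad\hbox{ for every ellipsoid } K\subset\R^d \eqno (1.4)$$
then $R$ is bounded from $L^r$ to $L^s$ whenever $p<r\leq s<q$.
\end{theorem}

Condition $(1.4)$ is of course necessary for boundedness from $L^p$ to $L^q$. By duality, $R$ maps $L^p$ to $L^q$ exactly when it maps $L^{q'}$ to $L^{p'}$. So Theorem 1.1 determines the whole type set of $R$ up to its boundary.

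\subsection{Oberlin's condition}

Stein [S1] asked for a description of $L^p$ improving measures in terms of their size. Oberlin [O1][O2] observed that if $R$ maps $L^p$ to $L^q$ and $\sigma={1\over p}-{1\over q}$, then
$$\mu(K)\leq C|K|^\sigma\quad\hbox{ for every ellipsoid } K\subset\R^d \eqno (1.5)$$
The center of $K$ is arbitrary here. The natural converse would be a bound on the line $q=p'$, and for surfaces it is true.

\begin{theorem}
Let $k=2$, and suppose that $(1.5)$ holds for some $0<\sigma\leq1$. Let $p={2\over 1+\sigma}$. Then $R$ is bounded from $L^r$ to $L^s$ whenever $p<r\leq s<p'$.
\end{theorem}

In higher dimensions we obtain the converse with the loss of a factor of two.

\begin{theorem}
Let $k$ be arbitrary, let $\phi=\psi$, and suppose that $(1.5)$ holds for some $0<\sigma\leq 1$. Then $R$ is bounded from $L^r$ to $L^s$ whenever ${2\over1+\sigma}<r\leq s<2$. Consequently $R$ is bounded from $L^r$ to $L^{r'}$ whenever $0\leq {1\over r}-{1\over r'}<{\sigma\over 2}$.
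\end{theorem}

We prove no endpoint estimates, and we leave open whether Theorems 1.1 and 1.2 hold for $k\geq 3$.

\subsection{Some history}

For hypersurfaces with nonvanishing Gaussian curvature the type set was found by Littman [L]. Degenerate curves are well understood, through the work of Seeger [Se] in the plane and of Christ [C] and Tao and Wright [TW] in higher dimensions. Oberlin [O1] proved restricted type estimates for affine measure on hypersurfaces under a multiplicity hypothesis.

For degenerate surfaces in $\R^3$ with ordinary surface measure, there are results for convex surfaces [ISS] and for homogeneous and mixed homogeneous graphs [FGU][DZ]. Schwend [Sc] completed the case of mixed homogeneous polynomials, and proposed it as a model for the general real analytic case. Greenblatt [G2] treated real analytic surfaces under conditions on the Hessian determinant and on Newton polygons. In higher codimension most work concerns model surfaces or imposes a nondegeneracy condition; see [DG][Ri][O3][Gr1].

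The closest earlier results are Gressman's. In [Gr2] he constructed a canonical affine measure on submanifolds of any dimension, and showed that it satisfies $(1.5)$ under a regularity assumption. In [Gr3] he gave a necessary and sufficient testing condition for a large class of algebraic Radon-like operators. For $(1.1)$ it applies on the line $(d-k)q=dp$, which is an edge of the largest possible type set. We take from [Gr3], which builds on [Z], the idea of using Guth's visibility theorem to attach an ellipsoid to each point of a set.

\subsection{Alternative formulations of the conditions}

Write $c_1^0={1\over p}$ and $c_2^0=1-{1\over q}$. Let $K$ be an ellipsoid centered at the origin, and let $T$ be a union of $l$ translates of $K$. The integral of $R1_K$ over $T+K$ is at least $\mu(T)|K|$. By H\"older's inequality, $(1.4)$ therefore implies that
$$\mu(T)\leq C\,l^{\,c_2^0}\,|K|^{c_1^0+c_2^0-1} \eqno (1.6)$$
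The proof of Theorem 1.1 uses only $(1.6)$. The case $l=1$ of $(1.6)$ is Oberlin's condition. The index $g$ of [G1] corresponds to restricting $(1.5)$ further, to ellipsoids with only one short axis.

\section{The visibility theorem and some consequences}

Let $\Sigma_Q$ denote the zero set of a polynomial $Q$, and let ${\bf n}$ denote a unit normal at its smooth points. The following theorem is due to Guth [Gu]; see also [CV]. The form we use is Theorem 2.1 of [ZK], with equal weights on the cubes.

\begin{theorem}
Let $\mathcal C$ be a finite nonempty set of unit lattice cubes in $\R^d$. There are an integer $D\geq1$ and a probability measure $\varrho$ on the nonzero polynomials of degree at most $D$ such that for each ${\sf c}\in\mathcal C$,
$$\|w\|_{\sf c}=\int\!\!\int_{\Sigma_Q\cap{\sf c}}|w\cdot{\bf n}|\,d\mathcal H^{d-1}\,d\varrho(Q)$$
is a norm on $\R^d$ whose unit ball has volume at most $C_dD^{-d}\,\#\mathcal C$.
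\end{theorem}

We need a version in which several sets appear at once.

\begin{lemma}
To each finite union of dyadic cubes $E\subset\R^d$ one can assign a piecewise constant function $B_E:E\to GL_d(\R)$, with $|\det B_E|=C_d|E|$, such that the following holds. Let $\pi_1,\dots,\pi_j:\R^m\to\R^d$ and $f_{j+1},\dots,f_m:\R^m\to\R$ be polynomial maps of degree at most $N$. Let $E_1,\dots,E_j$ be such sets, and let $\xi_i$ be one of the rows of $B_{E_i}^{-1}$, viewed as a 1-form on $E_i$. Then
$$\int_{\{\pi_i\in E_i,\ |f_l|\leq1\hbox{\scriptsize\ for all }i,l\}}|\pi_1^*\xi_1\wedge\dots\wedge\pi_j^*\xi_j\wedge df_{j+1}\wedge\dots\wedge df_m|\leq C(d,m,N) \eqno (2.1)$$
\end{lemma}

\noindent{\bf Proof.} Write $E$ as a union of cubes of a common side $t$, and apply Theorem 2.1 to $t^{-1}E$. The dual unit ball of $\|\cdot\|_{\sf c}$ consists of the vectors $\int\!\int\beta\,{\bf n}\,d\mathcal H^{d-1}d\varrho$ with $|\beta|\leq1$. Its volume is at least $cD^d/\#\mathcal C$, so it contains $d$ vectors whose determinant is at least a constant times this.

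After scaling back, we obtain for each cube ${\sf c}$ of $E$ a set of $d$ covectors of the form
$${1\over Dt^d}\int\!\!\int_{\Sigma_Q\cap{\sf c}}\beta\,{\bf n}\,d\mathcal H^{d-1}\,d\varrho(Q),\qquad|\beta|\leq1$$
whose determinant is at least $c/|E|$ in absolute value. Shrink them so that equality holds, and use them as the rows of $B_E^{-1}$ on ${\sf c}$.

By multilinearity, the left side of $(2.1)$ is at most $\prod_i(D_it_i^d)^{-1}$ times an average, over polynomials $Q_1,\dots,Q_j$, of
$$\int|\pi_1^*{\bf n}(\zeta_1)\wedge\dots\wedge\pi_j^*{\bf n}(\zeta_j)\wedge df_{j+1}\wedge\dots\wedge df_m|\,d\zeta_1\cdots d\zeta_j\,d\omega$$
The integration is over $\omega\in\R^m$ and $\zeta_i\in\Sigma_{Q_i}$ with $|f_l(\omega)|\leq1$ and $|\pi_i(\omega)-\zeta_i|\leq\sqrt d\,t_i$. We may take the $Q_i$ to be square-free.

The integrand is the Jacobian of the map $(\omega,\zeta)\mapsto((\pi_i(\omega)-\zeta_i)_i,(f_l(\omega))_l)$, whose values lie in a set of volume $C\prod_it_i^d$. By B\'ezout's theorem, each point has at most $N^m\prod_iD_i$ nondegenerate preimages. The area formula now gives $(2.1)$. \qed

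\medskip
For Theorem 1.3 we will also use Yomdin's theorem on near-critical values ([Y], or Chapter 7 of [YC]).

\begin{theorem}
Let $G:\R^k\to\R^d$ be a polynomial map of degree at most $N$, and let $\lambda_1\geq\dots\geq\lambda_k\geq1$. Let $S$ be the set of points in a ball of radius 1 at which the $i$th singular value of $dG$ is at most $\lambda_i$ for every $i$. Then $G(S)$ can be covered by $C(k,d,N)\lambda_1\cdots\lambda_k$ unit balls.
\end{theorem}

\section{Preliminary lemmas and an overview of the proofs}

\subsection{Preliminary lemmas}

The first lemma puts a hypothetical counterexample into a convenient form. It holds for all $k$. We write $g_0=\psi$ and $a_0=1$.

\begin{lemma}
Let $1\leq p<q\leq\infty$, $c_1^0={1\over p}$ and $c_2^0=1-{1\over q}$. Suppose that $R$ is not bounded from $L^r$ to $L^s$ for some $p<r\leq s<q$. Then there are positive constants $\eta,\eta',C_1,b_1,b_2$ such that the numbers $c_i=c_i^0-\eta$ satisfy $b_i\leq c_i$, such that $b_1+b_2>1$, and such that the following holds for every large integer $N$.

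There is a sequence of scales $\delta=\delta_n\leq2^{-n}$, and for each of them the following objects.

\noindent{\bf a)} A ball $\mathcal D$ of radius $\delta^{\eta'}$ meeting ${\rm supp}\,\psi$, and numbers $\delta^{C_1}\leq\rho_i\leq C$ for $0\leq i\leq m$.

\noindent{\bf b)} A function $0\leq\chi\leq1$ supported in the part of $\mathcal D$ where $\rho_i\leq|g_i|\leq4\rho_i$ for all $i$.

\noindent{\bf c)} Finite unions of dyadic cubes $E$ and $F$, contained in a fixed ball.

\noindent Let $P$ be the Taylor polynomial of $\gamma$ of degree $N$ at the center of $\mathcal D$, let $\phi_0=\prod_i\rho_i^{a_i}$, and put
$$\Lambda(E',F')=\int\!\!\int1_{E'}(x)\,1_{F'}(x+P(u))\,\chi(u)\,du\,dx,\qquad\Lambda=\Lambda(E,F)$$
Then
$$\phi_0\Lambda\geq\delta^{-\eta}|E|^{c_1}|F|^{c_2} \eqno (3.1)$$
$$\min(\Lambda,|E|,|F|,\phi_0,\phi_0^{-1})\geq\delta^{C_1} \eqno (3.2)$$
$$\Lambda(E',F')\leq2\Lambda\Big({|E'|\over|E|}\Big)^{b_1}\Big({|F'|\over|F|}\Big)^{b_2}\quad\hbox{ for all Borel } E'\subset E,\ F'\subset F \eqno (3.3)$$
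\end{lemma}

\noindent{\bf Proof.} Suppose that for arbitrarily small $\eta>0$ one had $\langle R1_E,1_F\rangle\leq C|E|^{c_1^0-3\eta}|F|^{c_2^0-3\eta}$ for all sets in any given ball. The same would then hold for all smaller exponents. When the exponents add up to at least 1, summing over unit cubes removes the restriction to a ball. Marcinkiewicz interpolation would then give the $L^r$ to $L^s$ bound.

So for some $\eta$, small enough that $c_1+c_2>1$ and $c_i>2\eta$, there are finite unions of dyadic cubes $E^0,F^0$ in a fixed ball such that $\langle R1_{E^0},1_{F^0}\rangle\big/(|E^0|^{c_1-2\eta}|F^0|^{c_2-2\eta})$ is as large as we please. Put $\delta=|E^0||F^0|$. Then $\delta$ can be taken arbitrarily small, and
$$\langle R1_{E^0},1_{F^0}\rangle\geq\delta^{-2\eta}|E^0|^{c_1}|F^0|^{c_2}\geq\delta$$
Below, exponents of $\delta$ called $C$ do not depend on $N$, and $\delta$ is small in terms of $N$.

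For $i\geq1$ the function $g_i$ has no zero of infinite order, so its sublevel sets have measure decaying like a power. By H\"older's inequality, if $C$ is large then the set where $|g_i|\leq4\delta^C$ for some $i\geq0$ has $\phi\,du$ measure at most $\delta^2$. We discard it. Put $\eta'={\eta\over2k}$. Decompose the rest dyadically in the $|g_i|$ and into balls of radius $\delta^{\eta'}$. This uses $O(\delta^{-\eta/2}|\log\delta|^{m+1})$ smooth cutoffs $\chi$ as in b), each with $|\nabla\chi|\leq\delta^{-C}$. For one of them, $(3.1)$ holds for $E^0,F^0$ with an extra factor of 4, and with $\gamma$ in place of $P$.

By $(1.3)$ and compactness, there is an $m_0$ such that $\sum_{1\leq|I|\leq m_0}|\xi\cdot\partial^I\gamma|\geq c|\xi|$ on $\mathcal D$. The same holds for $P$ if $N>m_0$. The van der Corput estimate ([S2], p. 342) gives
$$\Big|\int e^{-i\xi\cdot\gamma}\chi\,du\Big|+\Big|\int e^{-i\xi\cdot P}\chi\,du\Big|\leq\delta^{-C}(1+|\xi|)^{-{1\over m_0}} \eqno (3.4)$$
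The difference of the two integrals is also $O(|\xi|\delta^{N\eta'})$. For large $N$ it is therefore uniformly smaller than any prescribed power of $\delta$. By Plancherel's theorem, $(3.1)$ holds for $E^0,F^0$ and $P$ with an extra factor of 2.

By $(3.4)$ and Sobolev embedding, $\Lambda(E',F')\leq\delta^{-C}|E'|^{1/2}|F'|^{1/2+\epsilon_0}$ for some $\epsilon_0(d,m_0)>0$. Also $\Lambda(E',F')\leq\min(|E'|,|F'|)$. Choose $(b_1,b_2)$ slightly above the point $(c_1,c_2)/(c_1+c_2)$, so that $b_i\leq c_i$ and $b_1+b_2>1$. A geometric mean of the three bounds gives, for some fixed $\epsilon_1>0$,
$$\Lambda(E',F')\leq\delta^{-C}(|E'||F'|)^{\epsilon_1}|E'|^{b_1}|F'|^{b_2} \eqno (3.5)$$
So $\Lambda(E',F')|E'|^{-b_1}|F'|^{-b_2}$ has a finite supremum over Borel sets $E'\subset E^0$, $F'\subset F^0$ of positive measure. Let $E,F$ be finite unions of dyadic cubes attaining at least half of it. Then $(3.3)$ holds, and $(3.1)$ holds because $b_i\leq c_i$. The supremum is at least $\delta^C$, so $(3.5)$ gives $(3.2)$. \qed

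\medskip
The second lemma is where two-dimensionality is essential. Its last step is the familiar construction of a maximal destabilizing subspace; compare the critical subspaces of [BCCT].

\begin{lemma}
Let $\kk_1,\kk_2$ be real closed subfields of a real closed field $\kk_*$, and let $\kk=\kk_1\cap\kk_2$. Let $W_1,W_2,L$ be subspaces of $\kk_*^d$, with $W_i$ defined over $\kk_i$. Suppose that $j=\dim L\leq2$, and that $L$ is defined over a field of transcendence degree $e\leq2$ over $\kk$. Put
$$\nu=\dim(W_1+W_2+L),\qquad b=2\nu-\dim W_1-\dim W_2$$
Let $\theta>0$, and assume that $\theta\geq1$, or $j\leq1$, or $e\leq1$. Then there is a subspace $V$ defined over $\kk$ such that
$$(1+\theta)\dim(V\cap L)-\dim V\geq(1+\theta)j-\nu-\theta b \eqno (3.6)$$
\end{lemma}

\noindent{\bf Proof.} If $b\geq j$, take $V=0$. If $b=0$, then $W_1=W_2\supset L$, and this subspace is defined over $\kk$; take it for $V$. There remains the case $b=1$, $j=2$. By symmetry we may assume that $L\subset W_2$ and that $W_1$ is a hyperplane in $W_2$. The right side of $(3.6)$ is now $2+\theta-\nu$.

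Adjoin $\sqrt{-1}$ to obtain algebraically closed fields $\bar\kk,\bar\kk_1,\bar\kk_2\subset\Omega$, with $\bar\kk_1\cap\bar\kk_2=\bar\kk$. Let $\Ss$, $\Gamma_1$, $\Gamma_2$ be the smallest subvarieties of the Grassmannian of planes in $\Omega^d$ which contain $L$ and are defined over $\bar\kk$, $\bar\kk_1$, $\bar\kk_2$ respectively. They are irreducible, $\Gamma_i\subset\Ss$, and $\dim\Ss\leq e$. For subspaces $V\subset\Omega^d$ put
$$\varphi(V)=(1+\theta)\min_{L'\in\Ss}\dim(V\cap L')-\dim V,\qquad\Y(V)=\{L'\in\Ss:L'\cap V\neq0\}$$
We claim that $\varphi(V)\geq2+\theta-\nu$ for some $V$. If $\Y(W_1)=\Ss$, take $V=W_1$. So suppose that $\Y(W_1)\neq\Ss$.

Every plane in $W_2$ meets $W_1$. The conditions $L'\in\Y(W_1)$ and $L'\subset W_2$ are closed, are defined over $\bar\kk_1$ and $\bar\kk_2$ respectively, and are satisfied by $L$. Hence
$$\Gamma_1\cup\Gamma_2\subset\Y(W_1)\subset\Y(W_2)$$
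In particular $\dim\Gamma_i<\dim\Ss\leq2$. If $\Gamma_2$ were a curve, it would be a component of $\Y(W_1)$. It would then be defined over $\bar\kk_1$, hence over $\bar\kk$, and so would contain $\Ss$. This is impossible, so $\Gamma_2$ is a point.

If $\Gamma_1$ were a point too, $L$ would be defined over $\bar\kk$, and we would have $\Ss=\{L\}=\Y(W_1)$. So $\Gamma_1$ is a curve. Thus $e=2$, and our assumptions give $\theta\geq1$. Moreover $\Y(W_2)=\Ss$, since otherwise $\Gamma_1$ would be a component of $\Y(W_2)$, giving the same contradiction as before.

The space $W_2$ is not defined over $\bar\kk_1$. For otherwise it would be defined over $\bar\kk$, so it would contain every $L'\in\Ss$, and then $\Y(W_1)=\Ss$. Hence some automorphism of $\Omega$ over $\bar\kk_1$ takes $W_2$ to a different space $W_2'$. It preserves $W_1$ and $\Ss$, so $W_2\cap W_2'=W_1$ and $\Y(W_2')=\Ss$.

A plane $L'\in\Ss\setminus\Y(W_1)$ meets $W_2$ and $W_2'$ in different lines, and so lies in $W_2+W_2'$. By density this holds for all $L'\in\Ss$. Therefore
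$$\varphi(W_2+W_2')=2(1+\theta)-(\nu+1)\geq2+\theta-\nu$$
This proves the claim.

Since $\Ss$ is irreducible, the minima for finitely many subspaces are attained at a common $L'$. It follows that $\varphi(V+V')+\varphi(V\cap V')\geq\varphi(V)+\varphi(V')$, so $\varphi$ has a unique largest maximizer $V$. The variety $\Ss$ is invariant under complex conjugation, because $L$ is. It is therefore invariant under all automorphisms of $\Omega$ over $\kk$, and so is $V$. Thus $V$ is defined over $\kk$, and it satisfies $(3.6)$. \qed

\subsection{Overview of the proofs of Theorems 1.1 and 1.2}

We start from the sets $E,F$ of Lemma 3.1. They need not be convex, but Lemma 2.2 attaches to each of their points an ellipsoid of the right volume. B\'ezout's theorem shows that if $x\in E$ and $y\in F$ are incident, then their two ellipsoids nearly agree modulo the tangent plane of the surface. This is Lemma 4.2.

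We have no control over how these ellipsoids vary from point to point. So we compare them with a fixed ellipsoid $K^*$, chosen to be the best test set for the part of the surface in use. The comparison is made one scale at a time. At a single scale the ellipsoids become subspaces, and the needed inequality is Lemma 3.2. Its hypothesis on $\kk_1\cap\kk_2$ says that $(E,F)$ cannot be cut into many pieces which do not interact, and this follows from $(3.3)$. The case not covered by Lemma 3.2 occurs only when $d=3$, and there we use the Gaussian curvature.

To make these notions exact, we pass to a limit in which only the exponents of $\delta$ survive. The fields we use are versions of Robinson's asymptotic field [Ro], and the choice of ultrafilter is modeled on the wide types of [H]. No results from these two papers are needed.

\section{The proofs of Theorems 1.1 and 1.2}

Let $k=2$. For Theorem 1.2 take $q=p'$, so that $c_1^0=c_2^0={1+\sigma\over2}$. In both theorems $c_1^0\geq c_2^0$. We assume that the conclusion fails, and apply Lemma 3.1. Put
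$$\tau=c_1+c_2-1,\qquad\theta={1-c_1\over\tau},\qquad C_2={2C_1+1\over\eta}+1$$
Thus $c_2=\tau(1+\theta)$. We take $N$ large enough that $N\eta'>C_1+C_2+2$, and fix $0<\epsilon<\min(\eta',\eta/5)$. The letter $\epsilon'$ will denote an arbitrarily small positive number.

\subsection{Orders of magnitude}

For the $n$th scale let
$$A_n=\{(x,u):x\in E,\ \chi(u)>0,\ y=x+P(u)\in F\}$$
We give $A_n$ the measure $dm=\chi(u)\,dx\,du$, which has mass $\Lambda$. Let $A$ be the disjoint union of the $A_n$. We regard $\delta$, $|E|$, $\Lambda$, $x$, $y$, $u$ and so on as functions on $A$.

Call a Borel set $Z\subset A$ {\it small} if for some $c>0$ one has $m(Z\cap A_n)\leq\delta^c\Lambda$ for all large $n$. A finite union of small sets is small, and $A$ is not small. So there is an ultrafilter $\U$ of Borel sets containing no small set. We write ``a.e.'' for ``on some set in $\U$''. For a real Borel function $a$ on $A$ define
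$$v(a)=\lim_{\U}{\log|a|\over\log\delta}\in[-\infty,\infty]$$
For a vector, $v$ is the minimum over the components. We abbreviate $v(|E|)$ to $v(E)$, and similarly for $F$. Chebyshev's inequality shows that if $Z\in\U$ and $M$ depends only on $n$, then
$$\int_{Z\cap A_n}|a|\,dm\leq M\hbox{ for all large }n\quad\Longrightarrow\quad v(a)\geq v(M)-v(\Lambda) \eqno (4.1)$$

The functions with $v>-\infty$, modulo those with $v=\infty$, form a field $\LL$ with valuation $v$. Let $\OO=\{v\geq0\}$, and let $\kk_*=\OO/\{v>0\}$ be the residue field. An identity in $\LL$ holds for the representing functions up to an error which is a.e.\ smaller than any given power of $\delta$. Such errors will not matter.

Call a function {\it nearly constant} if for each $\epsilon'$ there is a $Z\in\U$ such that the function takes at most $\delta^{-\epsilon'}$ values on each $Z\cap A_n$. These functions give a subfield $\K\subset\LL$, which contains every power $\delta^\lambda$. The functions $\Phi(n,x,a)$, with $\Phi$ Borel and $a$ a nearly constant vector, give a larger subfield $\LL_1$. The functions $\Phi(n,y,a)$ give a subfield $\LL_2$. Let $\kk,\kk_1,\kk_2$ be the residue fields of $\K,\LL_1,\LL_2$. Since roots of polynomials can be selected in a Borel way, all these fields are real closed.

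\begin{lemma}
$\kk_1\cap\kk_2=\kk$.
\end{lemma}

\noindent{\bf Proof.} Suppose that $|\Phi_1(n,x,a)-\Phi_2(n,y,a)|\leq\delta^c$ a.e.\ for some $c>0$. It suffices to show that $l=\lfloor\delta^{-c}\Phi_1\rfloor$ is nearly constant, since $\delta^cl$ has the same residue as $\Phi_1$.

Fix $\epsilon'$, and let $\epsilon''=\epsilon'(b_1+b_2-1)$. We may restrict to a set in $\U$ on which $a$ takes at most $\delta^{-\epsilon''/2}$ values. For each such value and each integer $i$ put
$$E_i=\{x\in E:\lfloor\delta^{-c}\Phi_1\rfloor=i\},\qquad F_i=\{y\in F:|\delta^{-c}\Phi_2-i|\leq2\}$$
Then $\sum|E_i|\leq|E|$ and $\sum|F_i|\leq5|F|$, and a.e.\ we have $x\in E_l$ and $y\in F_l$. By $(3.3)$ and H\"older's inequality,
$$\sum_{|E_i|\leq\delta^{\epsilon'}|E|}\Lambda(E_i,F_i)\leq2\Lambda\,\delta^{\epsilon''}\sum_i\Big({|E_i|\over|E|}\Big)^{1-b_2}\Big({|F_i|\over|F|}\Big)^{b_2}\leq10\,\delta^{\epsilon''}\Lambda$$
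Adding over the values of $a$, we see that these indices account for a small set. For each value of $a$ there are at most $\delta^{-\epsilon'}$ other indices. So $l$ is nearly constant. \qed

\medskip
A {\it lattice} is an $\OO$-module $K=B\OO^d$ with $B\in GL_d(\LL)$, and we put $v(K)=v(\det B)$. It represents the ellipsoid which is the image of the unit ball under $B$.

We recall what Gaussian elimination gives if one always pivots on an entry of least valuation. If $K$ is a lattice and $K'\subset\LL^d$ is a finitely generated $\OO$-module, then $K$ has a basis $e_1,\dots,e_d$ such that $K'$ is generated by the vectors $\delta^{w_i}e_i$, for some $w_i\in(-\infty,\infty]$. The $e_i$ can be taken over any subfield containing $\K$ over which $K$ and $K'$ have generators. Also, if the columns of a matrix generate a lattice $K$, then $v(K)$ is the least valuation of its $d\times d$ minors.

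\subsection{The tangent module and the incidence inequality}

Apply Lemma 2.2 with $\pi_1$ the identity and the $f_l$ multiples of coordinate functions. This gives $\int_E\|B_E^{-1}\|\,dx\leq C$. By $(4.1)$ we then have $B_E(x)\in GL_d(\LL_1)$, and in the same way $B_F(y)\in GL_d(\LL_2)$. Put
$$K_1=B_E(x)\OO^d,\qquad K_2=B_F(y)\OO^d$$
Then $v(K_1)=v(E)$ and $v(K_2)=v(F)$.

The elements $u_1,u_2$ are algebraically independent over $\K$. Indeed, let $Q$ be a polynomial over $\K$ whose largest coefficient is 1. The sublevel set estimate for polynomials and $(3.2)$ show that $\{|Q(u)|\leq\delta^C\}$ is not in $\U$ if $C$ is large. So the field of rational functions $\K(u)$ is a subfield of $\LL$, and its elements can be differentiated in $u$. Its residue field has transcendence degree at most 2 over $\kk$, since a relation between three elements can be normalized and then reduced.

Let $f_1,f_2\in\K[u]$ with $v(f_i)\geq0$. Consider the $2d+2$ forms given by the components of $B_E^{-1}dx$ and $B_F^{-1}dy$, together with $df_1$ and $df_2$. Write the wedge product of any $d+2$ of them as $a\,dx\,du$. Then
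$$v(a)\geq-v(\Lambda) \eqno (4.2)$$
To see this, apply $(2.1)$ with $\delta^{\epsilon'}f_i$ for each of the at most $\delta^{-\epsilon'}$ values of the coefficients of $f$. Then add, use $(4.1)$, and let $\epsilon'\to0$.

In particular $v(\det df)\geq v(E)-v(\Lambda)\geq-C_1$. We fix $f_1,f_2$ for which $h=-v(\det df)$ is within $\epsilon$ of its supremum over all such pairs. Let $X_1,X_2$ be the derivations of $\K(u)$ over $\K$ such that $X_if_j$ is the identity matrix. For a polynomial $g$ we have $X_1g=\det(dg,df_2)/\det df$, and similarly for $X_2$. Normalizing $g$ by a power of $\delta$ and using the choice of $f$, we get
$$v(X_ig)\geq v(g)-\epsilon \eqno (4.3)$$
By the quotient rule, $(4.3)$ holds for all $g\in\K(u)$. The element $J=\det(X_iu_j)$ has $v(J)=h\leq C_1$. Define
$$\Theta=\OO\,X_1P+\OO\,X_2P$$
Since $P$ differs from a constant by $O(\delta^{\eta'})$ on $\mathcal D$, $(4.3)$ shows that $\Theta\subset\OO^d$. One should think of $\Theta$ as the tangent space to the smallest algebraically defined piece of the surface which contains the incidences. That piece has area about $\delta^h$ in the $u$ variables.

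\begin{lemma}
Let $s_0=h+v(E)+v(F)-v(\Lambda)$. Then $v(K_1+K_2+\Theta)\geq s_0$.
\end{lemma}

\noindent{\bf Proof.} Let $XP$ be the matrix with columns $X_1P,X_2P$. Consider
$$\mathsf M=\begin{pmatrix}B_E&-B_F&XP\end{pmatrix},\qquad\mathsf N=\begin{pmatrix}B_E^{-1}&0\\B_F^{-1}&B_F^{-1}XP\\0&I\end{pmatrix}$$
Both have full rank, and $\mathsf M\mathsf N=0$. By the duality of Pl\"ucker coordinates, the maximal minors of $\mathsf M$ are, up to sign, a common multiple of the complementary minors of $\mathsf N$. The minor $\det B_F$ of $\mathsf M$ is complementary to the minor $\det B_E^{-1}$ of $\mathsf N$, so the multiple is $\det B_E\det B_F$.

The rows of $\mathsf N$ are our $2d+2$ forms, written in the coordinates $(x,f_1,f_2)$. Since $du=J\,df_1\,df_2$, $(4.2)$ shows that the maximal minors of $\mathsf N$ have valuation at least $h-v(\Lambda)$. So those of $\mathsf M$ have valuation at least $s_0$. \qed

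\subsection{Use of the testing hypothesis}

Let $\mathcal K$ be the set of lattices $K=B\OO^d$ with $B\in GL_d(\K)$ and $\delta^{C_2}\OO^d\subset K\subset\OO^d$.

\begin{lemma}
Under the hypothesis of either Theorem 1.1 or Theorem 1.2, every $K\in\mathcal K$ satisfies
$$c_2^0\,v(K+\Theta)-(1-c_1^0)\,v(K)\leq v(\phi_0)+h+5\epsilon \eqno (4.4)$$
\end{lemma}

\noindent{\bf Proof.} Let $G=B^{-1}P$. Among the elements $X_iG_l$ choose one of least valuation $w_1$. After relabeling, it is $X_1G_1$. Put $g=\delta^{-w_1}G_1$ and
$$Y_1=(X_1g)^{-1}X_1,\qquad Y_2=X_2-(X_2g)Y_1$$
These are the coordinate derivations for the pair $(g,f_2)$, so they commute. They are obtained from $X_1,X_2$ by a matrix in $GL_2(\OO)$, so they satisfy $(4.3)$, and $v(\det(Y_iu_j))=h$. Since $Y_2G_1=0$, we can write $Y_iG=\delta^{w_i}e_i$, where $e_1,\dots,e_d$ is a basis of $\OO^d$ and possibly $w_2=\infty$. With $\omega_i=\min(w_i,0)$ we have
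$$\Delta:=v(K+\Theta)-v(K)=\omega_1+\omega_2$$

We now parametrize a piece of the surface. The map $a\mapsto\hat a(t)=\sum_I(Y^Ia)\,t^I/I!$ is a ring homomorphism from $\K(u)$ to $\LL[[t_1,t_2]]$, and it takes $Y_i$ to $\partial_{t_i}$. By $(4.3)$, the coefficient of $t^I$ has valuation at least $v(a)-\epsilon|I|$. Let $\Psi(t)$ be the truncation of $\hat u(t)$ at a large degree $M$. At each point of $A$ this is a real polynomial map of the plane, which we consider on the square $S=\{|t_1|,|t_2|\leq\delta^{2\epsilon}\}$.

For $a\in\K[u]$, the polynomial $a\circ\Psi$ agrees with $\hat a$ through degree $M$. Its remaining terms, and their first derivatives, are $O(\delta^{\epsilon M-C_a})$ on $S$, with $C_a$ independent of $M$. Similarly, $\det d\Psi$ agrees through degree $M-1$ with the series of $\det(Y_iu_j)$, up to a remainder of the same kind.

Apply this to $u$ minus the center of $\mathcal D$, to the Taylor polynomials of degree $N$ of the $g_i$, and to $G$. If $M$ is large, then a.e.\ the following hold throughout $S$.

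\smallskip
\noindent(i) $\Psi(t)$ lies in the double of $\mathcal D$, and $|g_i(\Psi(t))|$ is comparable to $\rho_i$ for all $i$.

\noindent(ii) $|\det d\Psi(t)|\geq\delta^{h+\epsilon}$.

\noindent(iii) $|\partial_{t_i}(G\circ\Psi)(t)|\leq\delta^{\omega_i-\epsilon}$.

\smallskip
By (i), $\phi\circ\Psi\geq c\phi_0$ on $S$. By (ii) and B\'ezout's theorem, $\Psi$ has bounded multiplicity on $S$. So for every rectangle $S'\subset S$,
$$\mu(\gamma\circ\Psi(S'))\geq c\,\phi_0\,\delta^{h+\epsilon}|S'| \eqno (4.5)$$
Our choice of $N$ also ensures that $B^{-1}\gamma=G+O(\delta)$ on the double of $\mathcal D$.

Assume $(1.4)$. Divide $S$ into $O(\delta^\Delta)$ rectangles with sides at most $\delta^{2\epsilon-\omega_1}$ and $\delta^{2\epsilon-\omega_2}$. By (iii), $\gamma\circ\Psi$ maps each of them into a translate of the image of the unit ball under $B$. So $(1.6)$ and $(4.5)$ give
$$v(\phi_0)+h+5\epsilon\geq c_2^0\Delta+(c_1^0+c_2^0-1)v(K)$$
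This is $(4.4)$.

Now assume $(1.5)$ instead, and use the rectangle $S'=\{|t_i|\leq\delta^{2\epsilon-\omega_i/2}\}$. Given $I$ with $|I|\geq2$, choose $i$ with $I_i>0$ for which $\omega_i$ is largest. Then $v(Y^IG)\geq\omega_i-\epsilon|I|$, while $|t^I|\leq\delta^{2\epsilon|I|-\omega_i}$ on $S'$. So the nonlinear part of $G\circ\Psi$ is $O(\delta^\epsilon)$ on $S'$. The linear part is $\sum t_i\delta^{w_i}e_i$.

It follows that $B^{-1}\gamma\circ\Psi(S')$ lies in a translate of the parallelepiped with half-edges $\delta^{\omega_1/2}e_1$, $\delta^{\omega_2/2}e_2,e_3,\dots,e_d$. Hence $\gamma\circ\Psi(S')$ lies in an ellipsoid whose volume has valuation $v(K)+\Delta/2$. By $(1.5)$ and $(4.5)$,
$$v(\phi_0)+h+5\epsilon-{\Delta\over2}\geq\sigma\Big(v(K)+{\Delta\over2}\Big)$$
Since $c_1^0=c_2^0={1+\sigma\over2}$, this is again $(4.4)$. \qed

\subsection{The best ellipsoid}

For a lattice $K$ define
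$$\G_\theta(K)=(1+\theta)\,v(K+\Theta)-\theta\,v(K)$$
Then $\tau\G_\theta(K)=c_2v(K+\Theta)-(1-c_1)v(K)$. If $K\in\mathcal K$ then $v(K+\Theta)\geq0$, so $(4.4)$ gives
$$\tau\G_\theta(K)\leq v(\phi_0)+h+5\epsilon-\eta\,v(K) \eqno (4.6)$$

The function $\G_\theta$ attains its supremum $\G^*$ on $\mathcal K$, by the following diagonal argument. Choose $B_j\OO^d\in\mathcal K$ with $\G_\theta(B_j\OO^d)>\G^*-1/j$. Choose a decreasing sequence $Z_j\in\U$, with $Z_j$ disjoint from $A_1,\dots,A_{j-1}$, so that on each $Z_j\cap A_n$:
\begin{itemize}
\item $B_j$ takes at most $\delta^{-1/j}$ values;
\item $\|B_j\|\leq\delta^{-1/j}$ and $\|B_j^{-1}\|\leq\delta^{-C_2-1/j}$;
\item the real number obtained from the formula for $\G_\theta$, by applying $\log|\cdot|/\log\delta$ to the relevant minors in place of $v$, exceeds $\G^*-1/j$.
\end{itemize}
Let $B=B_j$ on $Z_j\setminus Z_{j+1}$. On $Z_j\cap A_n$ this matrix takes at most $n\delta^{-1/j}$ values. Since $\delta\leq2^{-n}$, it is nearly constant. So $K^*=B\OO^d$ is a maximizer.

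As $\G_\theta(\OO^d)=0$, $(4.6)$ gives $v(K^*)\leq C_2-1$, and so $K^*\supset\delta^{C_2-1}\OO^d$. Now let $K\supset\delta K^*$ be any lattice defined over $\K$. Then $K\cap\OO^d\in\mathcal K$. Passing from $K$ to $K\cap\OO^d$ does not decrease $v(K)$. It does not change $v(K+\Theta)-v(K)$, which depends only on the module $(K+\Theta)/K\cong\Theta/(K\cap\Theta)$. Therefore
$$\G_\theta(K)\leq\G_\theta(K^*)\quad\hbox{ for all lattices } K\supset\delta K^*\hbox{ defined over }\K \eqno (4.7)$$

Use $B$ to identify $K^*/\{aw:v(a)>0,\ w\in K^*\}$ with $\kk_*^d$. For a finitely generated module $K'$ and $\lambda\in\R$, let $(K')^\lambda$ be the image of $\delta^{-\lambda}K'\cap K^*$ in $\kk_*^d$. If $K'$ is generated by the $\delta^{w_i}e_i$ for a basis $e_i$ of $K^*$, then $(K')^\lambda$ is spanned by the residues of the $e_i$ with $w_i\leq\lambda$. Hence for any lattice $K'$,
$$v(K')=v(K^*)+\int_{-\infty}^\infty\big(d\cdot1_{\lambda\geq0}-\dim(K')^\lambda\big)\,d\lambda \eqno (4.8)$$
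From now on $e_i$ and $w_1,w_2$ refer to $K'=\Theta$. Let $\Theta^-$ be the union of the $\Theta^\lambda$ with $\lambda<0$.

\begin{lemma}
For every subspace $V\subset\kk_*^d$ defined over $\kk$,
$$(1+\theta)\dim\big((V+\Theta^0)/V\big)\geq d-\dim V \eqno (4.9)$$
$$(1+\theta)\dim(V\cap\Theta^-)\leq\dim V \eqno (4.10)$$
\end{lemma}

\noindent{\bf Proof.} Let $\tilde V\subset K^*$ be generated by lifts, defined over $\K$, of a basis of $V$. Let $t>0$ be small.

First take $K=\tilde V+\delta^tK^*$, so that $v(K)=v(K^*)+t\,{\rm codim}\,V$. Let $V'\subset K^*$ be generated by lifts of a basis of $V+\Theta^0$, chosen to include the $e_i$ with $w_i\leq0$. For small $t$,
$$K+\Theta\subset V'+\delta^tK^*+\sum_{w_i\leq0}\delta^{w_i}\OO e_i$$
So $v(K+\Theta)\geq v(K^*+\Theta)+t\,{\rm codim}(V+\Theta^0)$. By $(4.7)$ we get $(1+\theta)\,{\rm codim}(V+\Theta^0)\leq\theta\,{\rm codim}\,V$, which is $(4.9)$.

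Next take $K=K^*+\delta^{-t}\tilde V$, so that $v(K)=v(K^*)-t\dim V$. This time let $V'$ lift $V+\Theta^-$ and include the $e_i$ with $w_i<0$. For small $t$,
$$K+\Theta\subset\delta^{-t}V'+K^*+\sum_{w_i<0}\delta^{w_i}\OO e_i$$
So $v(K+\Theta)\geq v(K^*+\Theta)-t(\dim V-\dim(V\cap\Theta^-))$. Now $(4.7)$ gives $(4.10)$. \qed

\subsection{Comparison with the best ellipsoid}

Our goal in this subsection is the inequality
$$(1+2\theta)s_0-\theta\,v(E)-\theta\,v(F)\leq\G_\theta(K^*) \eqno (4.11)$$

\noindent{\bf Case 1: $\theta\geq1$.}

For each $\lambda$ we apply Lemma 3.2 to $W_1=K_1^\lambda$, $W_2=K_2^\lambda$ and $L=\Theta^\lambda$. This is legitimate by Lemma 4.1, since $K_i$ is defined over $\LL_i$, $K^*$ over $\K$, and $\Theta$ over $\K(u)$. Write $j_\lambda,\nu_\lambda,b_\lambda$ for the numbers in that lemma.

If $\lambda\geq0$ then $\Theta^\lambda\supset\Theta^0$, and by $(4.9)$ the left side of $(3.6)$ is at most $(1+\theta)j_\lambda-d$. If $\lambda<0$ then $\Theta^\lambda\subset\Theta^-$, and by $(4.10)$ the left side of $(3.6)$ is at most 0. In both cases
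$$d\cdot1_{\lambda\geq0}-\nu_\lambda-\theta b_\lambda\leq-(1+\theta)\,j_\lambda\,1_{\lambda<0} \eqno (4.12)$$
The space $(K_1+K_2+\Theta)^\lambda$ contains $W_1+W_2+L$. So Lemma 4.2, $(4.8)$ and $(4.12)$ give
\begin{align*}
(1+2\theta)s_0-\theta v(E)-\theta v(F)&\leq(1+2\theta)v(K_1+K_2+\Theta)-\theta v(K_1)-\theta v(K_2)\\
&\leq v(K^*)+\int\big(d\cdot1_{\lambda\geq0}-\nu_\lambda-\theta b_\lambda\big)\,d\lambda\\
&\leq v(K^*)-(1+\theta)\int_{\lambda<0}j_\lambda\,d\lambda
\end{align*}
The last integral equals $v(K^*)-v(K^*+\Theta)$, and $(4.11)$ follows. Note that the only properties of $K^*$ used here were $(4.9)$ and $(4.10)$.

\medskip
Suppose now that $\theta<1$. Taking $V=0$ in $(4.9)$ shows that $d=3$, $\dim\Theta^0=2$ and $\theta\geq{1\over2}$. In particular $w_1,w_2\leq0$. Put $G=B^{-1}P$ and $\tilde{\bf n}=X_1G\times X_2G$, so that $v(\tilde{\bf n})=w_1+w_2$. After permuting the columns of $B$, we may write $\tilde{\bf n}=\tilde n_3(z_1,z_2,1)$ with $z_i\in\K(u)$ and $v(z_i)\geq0$. The plane $\Theta^0$ has normal $(\bar z_1,\bar z_2,1)$, where bars denote residues.

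\medskip
\noindent{\bf Case 2: $\theta<1$, and $\bar z_1,\bar z_2$ are algebraically dependent over $\kk$.}

Each $\Theta^\lambda$ either has dimension at most 1 or equals $\Theta^0$. So Lemma 3.2 applies for every $\lambda$, with $j\leq1$ or $e\leq1$. The argument of Case 1 goes through unchanged.

\medskip
\noindent{\bf Case 3: $\theta<1$, and $\bar z_1,\bar z_2$ are algebraically independent over $\kk$.}

Keep $K^*$ fixed. Both sides of $(4.11)$ are affine functions of $\theta$. So it is enough to prove $(4.11)$ with $\theta$ replaced by ${1\over2}$ and, when $\theta>{1\over2}$, also with $\theta$ replaced by 1.

The second of these follows from Case 1, once we check $(4.9)$ and $(4.10)$ with 1 in place of $\theta$. This is clear for $(4.9)$. As for $(4.10)$, since $2(1+\theta)>3$ it forces $\dim(V\cap\Theta^-)\leq1$, and if this dimension is 1 it forces $\dim V\geq2$. So $2\dim(V\cap\Theta^-)\leq\dim V$, as required.

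For the value ${1\over2}$, put ${\bf n}=\partial_1P\times\partial_2P$ and $H=\det({\bf n},\partial_1{\bf n},\partial_2{\bf n})$. We first bound $H$ from above. This step is a form of Oberlin's estimate for affine surface measure [O1].

The minors of $\mathsf M$ formed from $XP$ and one column of $B_E$ are, up to sign, the components of $JB_E^T{\bf n}$. So $v(B_E^T{\bf n})\geq s_0-h$. For fixed $x$, the map $(t,u)\mapsto tB_E(x)^T{\bf n}(u)$, $0<t<1$, has Jacobian $t^2|\det B_E||H|$. It has bounded multiplicity where this Jacobian is nonzero. Hence the integral of $|H|$ over the set of $u$ with $|B_E^T{\bf n}|\leq\delta^{s_0-h-\epsilon'}$ is at most $C\delta^{3(s_0-h-\epsilon')}/|E|$. Integrating over $x\in E$ and using $(4.1)$, we get $v(H)\geq3(s_0-h)-v(\Lambda)$. Equivalently,
$$4h+v(H)\geq4s_0-v(E)-v(F) \eqno (4.13)$$

For a bound in the other direction, we claim that
$$v(\det(X_iz_j))\leq0 \eqno (4.14)$$
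Suppose instead that this valuation exceeds $4\epsilon'$. Then a.e.\ the point $u$ belongs to the set $S\subset\R^2$ on which $z=(z_1,z_2)$ is defined, $|f_1|,|f_2|\leq\delta^{-\epsilon'}$, and $|\det dz|\leq\delta^{4\epsilon'}|\det df|$. By the area formula and B\'ezout's theorem, $z(S)$ has area $O(\delta^{2\epsilon'})$. So $z(u)$ is within $O(\delta^{\epsilon'})$ of the boundary of $z(S)$.

By the Tarski--Seidenberg theorem, this boundary lies in the zero set of a polynomial $Q$ of bounded degree whose largest coefficient is 1. We can choose $Q$ as a function of $n$ and the coefficients of $f$ and $z$, so that its coefficients lie in $\K$. Then $v(Q(z_1,z_2))>0$. Taking residues gives a nontrivial relation between $\bar z_1$ and $\bar z_2$ over $\kk$, contrary to assumption. This proves $(4.14)$.

Since $\tilde{\bf n}=J(\det B)^{-1}B^T{\bf n}$, we have
$${J^4H\over(\det B)^2}=\det(\tilde{\bf n},X_1\tilde{\bf n},X_2\tilde{\bf n})=\pm\,\tilde n_3^3\det(X_iz_j)$$
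By $(4.14)$, it follows that $4h+v(H)\leq2v(K^*)+3(w_1+w_2)=2\G_{1/2}(K^*)$. Together with $(4.13)$, this is $(4.11)$ for the value ${1\over2}$. So $(4.11)$ holds in all cases.

\subsection{The end of the proofs of Theorems 1.1 and 1.2}

By Lemma 4.2, $v(F)=v(K_2)\geq s_0$. Also $1-c_1\leq1-c_2$. So $\tau$ times the left side of $(4.11)$ is
\begin{align*}
\tau s_0-(1-c_1)(v(E)-s_0)-(1-c_1)(v(F)-s_0)&\geq s_0-(1-c_1)v(E)-(1-c_2)v(F)\\
&=h+c_1v(E)+c_2v(F)-v(\Lambda)
\end{align*}
By $(4.6)$, $\tau$ times the right side of $(4.11)$ is at most $v(\phi_0)+h+5\epsilon$. Therefore
$$c_1v(E)+c_2v(F)\leq v(\phi_0)+v(\Lambda)+5\epsilon$$
But $(3.1)$ says that $v(\phi_0)+v(\Lambda)\leq c_1v(E)+c_2v(F)-\eta$. Since $5\epsilon<\eta$, this is a contradiction. Theorems 1.1 and 1.2 are proved.

\section{Manifolds of higher dimension}

We now prove Theorem 1.3. Suppose that its first assertion fails, and apply Lemma 3.1 with $c_1^0={1+\sigma\over2}$ and $c_2^0={1\over2}$. Take $N\eta'>C_1+1$. Since $\phi=\psi$, we have $\phi_0\leq C$. We work at a single small scale $\delta$, with $A_n$ and $m$ as in Section 4.1.

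Let $a$ be any $j\times j$ minor of $B_E(x)^{-1}dP(u)$. Take the wedge product of all $d$ components of $B_F^{-1}dy$, the corresponding $j$ components of $B_E^{-1}dx$, and the complementary $k-j$ forms $du_i$. In the coordinates $(y,u)$ one sees that this equals $\pm a\det B_F^{-1}\,dx\,du$. So Lemma 2.2 gives $\int|a|\,dm\leq C|F|$. As before, $\int\|B_E^{-1}\|\,dm\leq C$.

Hence on a set of $m$-measure at least $\Lambda/2$, all these minors are at most $C|F|/\Lambda$ and $\|B_E^{-1}\|\leq C/\Lambda$. For some $x\in E$, the section $S$ of this set has $\chi\,du$ measure at least $\Lambda/(2|E|)$. Fix this $x$, and put $G=B_E(x)^{-1}P$.

Classify the points of $S$ according to the dyadic size of $\max(1,\sigma_i)$, where $\sigma_1,\dots,\sigma_k$ are the singular values of $dG$. There are $O(|\log\delta|^k)$ classes. Since $\Lambda\leq|F|$, the bounds on the minors give $\prod_i\max(1,\sigma_i)\leq C|F|/\Lambda$ on $S$. By Theorem 2.3, $G(S)$ is covered by $C|\log\delta|^k|F|/\Lambda$ unit balls.

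By the choice of $N$, we have $B_E(x)^{-1}\gamma=G+O(\delta)$ on $\mathcal D$. So $\gamma(S)$ is covered by the same number of ellipsoids of volume $C|E|$. Now $(1.5)$ gives
$$\phi_0{\Lambda\over|E|}\leq C|\log\delta|^k\,{|F|\over\Lambda}\,|E|^\sigma$$
As $\phi_0\leq C$, this implies that $\phi_0\Lambda\leq C|\log\delta|^{k/2}|E|^{c_1^0}|F|^{c_2^0}$. For small $\delta$ this contradicts $(3.1)$.

The second assertion follows by interpolating the first with its dual. This completes the proof of Theorem 1.3.

\section{References}

\setlength{\parskip}{0.3em}

\noindent[BCCT] J. Bennett, A. Carbery, M. Christ, T. Tao, {\it The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. {\bf 17} (2008), 1343--1415.

\noindent[CV] A. Carbery, S. Valdimarsson, {\it The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem}, J. Funct. Anal. {\bf 264} (2013), 1643--1663.

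\noindent[C] M. Christ, {\it Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998), no. 19, 1033--1048.

\noindent[DZ] S. Dendrinos, E. Zimmermann, {\it On $L^p$-improving for averages associated to mixed homogeneous polynomial hypersurfaces in $\R^3$}, arXiv:1702.03988.

\noindent[DG] S. Drury, K. Guo, {\it Convolution estimates related to surfaces of half the ambient dimension}, Math. Proc. Cambridge Philos. Soc. {\bf 110} (1991), 151--159.

\noindent[FGU] E. Ferreyra, T. Godoy, M. Urciuolo, {\it Boundedness properties of some convolution operators with singular measures}, Math. Z. {\bf 225} (1997), 611--624.

\noindent[G1] M. Greenblatt, {\it Smooth and singular maximal averages over 2D hypersurfaces and associated Radon transforms}, Adv. Math. {\bf 377} (2021).

\noindent[G2] M. Greenblatt, {\it Hessian determinants and averaging operators over surfaces in $\R^3$}, arXiv:2112.01461.

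\noindent[Gr1] P. Gressman, {\it Generalized curvature for certain Radon-like operators of intermediate dimension}, arXiv:1609.02972.

\noindent[Gr2] P. Gressman, {\it On the Oberlin affine curvature condition}, Duke Math. J. {\bf 168} (2019), 2075--2126.

\noindent[Gr3] P. Gressman, {\it Testing conditions for multilinear Radon-Brascamp-Lieb inequalities}, arXiv:2201.12201.

\noindent[Gu] L. Guth, {\it The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. {\bf 205} (2010), 263--286.

\noindent[H] E. Hrushovski, {\it Stable group theory and approximate subgroups}, J. Amer. Math. Soc. {\bf 25} (2012), 189--243.

\noindent[ISS] A. Iosevich, E. Sawyer, A. Seeger, {\it On averaging operators associated with convex hypersurfaces of finite type}, J. Anal. Math. {\bf 79} (1999), 159--187.

\noindent[L] W. Littman, {\it $L^p$--$L^q$ estimates for singular integral operators arising from hyperbolic equations}, Proc. Sympos. Pure Math. {\bf 23} (1973), 479--481.

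\noindent[O1] D. Oberlin, {\it Convolution with measures on hypersurfaces}, Math. Proc. Cambridge Philos. Soc. {\bf 129} (2000), 517--526.

\noindent[O2] D. Oberlin, {\it Affine dimension: measuring the vestiges of curvature}, Michigan Math. J. {\bf 51} (2003), 13--26.

\noindent[O3] D. Oberlin, {\it Convolution estimates and model surfaces of low codimension}, arXiv:0706.3217.

\noindent[Ri] F. Ricci, {\it $L^p$--$L^q$ boundedness for convolution operators defined by singular measures in $\R^n$}, Boll. Un. Mat. Ital. A (7) {\bf 11} (1997), 237--252.

\noindent[Ro] A. Robinson, {\it Function theory on some nonarchimedean fields}, Amer. Math. Monthly {\bf 80} (1973), no. 6, part II, 87--109.

\noindent[Sc] J. Schwend, {\it Near optimal $L^p\to L^q$ estimates for Euclidean averages over prototypical hypersurfaces in $\R^3$}, arXiv:2012.15789.

\noindent[Se] A. Seeger, {\it Radon transforms and finite type conditions}, J. Amer. Math. Soc. {\bf 11} (1998), 869--897.

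\noindent[S1] E. Stein, {\it Harmonic analysis on $\R^n$}, in Studies in Harmonic Analysis, MAA Stud. Math. {\bf 13} (1976), 97--135.

\noindent[S2] E. Stein, {\it Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\noindent[TW] T. Tao, J. Wright, {\it $L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. {\bf 16} (2003), 605--638.

\noindent[Y] Y. Yomdin, {\it The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. {\bf 264} (1983), 495--515.

\noindent[YC] Y. Yomdin, G. Comte, {\it Tame geometry with application in smooth analysis}, Lecture Notes in Math. {\bf 1834}, Springer, 2004.

\noindent[Z] R. Zhang, {\it The endpoint perturbed Brascamp--Lieb inequalities with examples}, Anal. PDE {\bf 11} (2018), 555--581.

\noindent[ZK] P. Zorin-Kranich, {\it Kakeya--Brascamp--Lieb inequalities}, arXiv:1807.09604.

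\end{document}
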